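\documentclass{amsart}
\usepackage{amssymb}
\usepackage[hmarginratio={1:1},vmarginratio={1:1},textwidth=450pt,heightrounded]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rn}{\R^n}
\newcommand{\loc}{\textnormal{loc}}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\diverg}{div}
\numberwithin{equation}{section}

\begin{document}

\title[Failure of Lipschitz regularity for the symmetric $p$-Laplace system]{Failure of local Lipschitz regularity of solutions to the $p$-Laplace system with symmetric gradient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the system $\diverg(|Eu|^{p-2}Eu)=0$, where $Eu$ is the symmetric part of the gradient of $u\colon\Rn\to\Rn$. For every sufficiently large $p$ and every $n\geq C_0p$, with $C_0$ an absolute constant, we construct a weak solution that is not locally Lipschitz. It is homogeneous of degree less than one. Thus Uhlenbeck's theorem and its Orlicz version do not extend to the symmetric gradient, and the known second order regularity of solutions cannot be improved to boundedness of $Eu$.
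\end{abstract}
\maketitle

\section{Introduction}

This article concerns the Orlicz--Laplace system with symmetric gradient,
\begin{equation}\label{eq:OL}
-\diverg\Big(\frac{\vp'(|Eu|)}{|Eu|}Eu\Big)=0\quad\text{in }\Omega,\qquad Eu:=\tfrac12(Du+Du^T),
\end{equation}
where $\Omega\subset\Rn$ is open, $u\colon\Omega\to\Rn$, and $\vp$ is an Orlicz function. The model case is
\begin{equation}\label{eq:p}
-\diverg(|Eu|^{p-2}Eu)=0.
\end{equation}
Such systems describe power law plasticity and, when a pressure is added, generalized Newtonian fluids \cite{FS}. We show that weak solutions of \eqref{eq:p} can have unbounded gradient.

We first recall what is known for the full gradient. There the regularity theory has two steps. The first is a second order estimate, which places $|Du|^{(p-2)/2}Du$ in $W^{1,2}_\loc$. The second uses that $|Du|^p$ is a subsolution of a scalar elliptic equation, and leads to boundedness and H\"older continuity of $Du$. For systems this is Uhlenbeck's theorem \cite{U}. For Orlicz growth see Lieberman \cite{L} and Diening, Stroffolini and Verde \cite{DSV}. Finer second order results concern the fields
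$$V_\psi(\xi):=\frac{\psi'(|\xi|)}{|\xi|}\xi.$$
Cianchi and Maz'ya \cite{CM} treated $\psi=\vp$. Karppinen and Sarsa \cite{KS} proved in the scalar case that $V_\psi(\nabla u)\in W^{1,2+\delta}_\loc$ whenever $\psi$ is close to $\vp$. Boundedness of the gradient is an input to their proof. See \cite{Kim} for recent progress in this direction.

For the symmetric gradient the first step survives: $|Eu|^{(p-2)/2}Eu\in W^{1,2}_\loc$. Estimates of this kind are known for Orlicz growth, for fluids, and up to the boundary \cite{DK,BR,BD}. In the plane they lead to $C^{1,\alpha}$-regularity, see for instance \cite{KMS}, and in higher dimensions there are partial regularity results \cite{FS}. The second step has no known counterpart. Whether all solutions of \eqref{eq:p} are locally Lipschitz when $n\geq3$ is a long-standing question. To our knowledge there has been neither a proof nor a counterexample. We answer it in the negative.

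\begin{theorem}[Main result]\label{thm:main}
There are absolute constants $p_0>2$ and $C_0>0$ with the following property. For every $p\geq p_0$ there are a dimension $n_p\leq C_0p$, a number $k\in(0,1)$, and a weak solution
$$u\in W^{1,p}_\loc(\R^{n_p};\R^{n_p})\cap C^1(\R^{n_p}\setminus\{0\};\R^{n_p})$$
of \eqref{eq:p} which is positively homogeneous of degree $k$ and satisfies
\begin{equation}\label{eq:blowup}
c|x|^{k-1}\leq|Eu(x)|\leq C|x|^{k-1}
\end{equation}
for some $c,C>0$. Consequently, for all $p\geq p_0$ and $n\geq C_0p$, the system \eqref{eq:p} has a weak solution in $\Rn$ that is not locally Lipschitz.
\end{theorem}

By convexity, $u$ is a local minimizer of $\int|Eu|^p\,dx$. The singularity is not caused by the degeneracy of \eqref{eq:p} at $Eu=0$, as the next statement shows.

\begin{corollary}[Orlicz--Laplace system]\label{cor:Orlicz}
Let $p\geq p_0$ and $n\geq C_0p$, and let $\vp$ be an Orlicz function.
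\begin{enumerate}
\item If $\vp(t)=t^p/p$ for all large $t$, then \eqref{eq:OL} has a weak solution in a ball that is not locally Lipschitz.
\item If $\vp(t)/t^p$ has a finite positive limit as $t\to\infty$, as for $\vp(t)=(1+t^2)^{p/2}-1$, then there is no constant $C$ such that
\begin{equation}\label{eq:noest}
\|Ev\|_{L^\infty(B_{1/2})}\leq C\big(1+\|Ev\|_{L^p(B_1)}\big)
\end{equation}
for all weak solutions $v$ of \eqref{eq:OL} in $B_1$.
\end{enumerate}
\end{corollary}

The example also limits Calder\'on--Zygmund theory and second order regularity for \eqref{eq:p}.

\begin{corollary}[Limits of higher integrability]\label{cor:HI}
Let $p\geq p_0$ and $n\geq C_0p$. There is a weak solution of \eqref{eq:p} in $\Rn$ such that $Eu\notin L^s_\loc$ for some $s<\infty$, and $V_\psi(Eu)\notin W^{1,n}_\loc$ for every Orlicz function $\psi$.
\end{corollary}

The closest earlier examples concern general convex integrands $F(Du)$. Ne\v{c}as \cite{N} found a Lipschitz minimizer that is not $C^1$. \v{S}ver\'ak and Yan \cite{SY} found non-Lipschitz minimizers, and Mooney and Savin \cite{MS} found singular minimizers in low dimensions. From these works we take the idea of using homogeneous equivariant maps. There the integrand is built to fit a given map, whereas here it is prescribed. Our symmetry group is a product of two orthogonal groups, familiar from the theory of minimal cones \cite{BDG}.

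The proof goes as follows. We write $\Rn=\R^{d_1}\times\R^{d_2}$ and reduce \eqref{eq:p} to an ordinary differential system in the angle between $x$ and $\R^{d_1}$. We let $n$ and $p$ tend to infinity at the same rate, with $1-k$ exponentially small. A solution that is regular on $\R^{d_1}$ stays close to a linear map until an exponentially growing mode, excited by the defect $1-k$, reaches size one. The solution then crosses a \emph{layer} of width about $1/n$ and enters a \emph{wall} of width about $1/\sqrt n$, which is governed by a scalar Riccati equation. A second solution is started from $\R^{d_2}$. We join the two in the middle of the wall by the Poincar\'e--Miranda theorem. The Riccati equation forces the wall to lie off center, and we compensate for this by taking $d_1-d_2$ of order $\sqrt n$.

Section \ref{sec:prel} contains the definitions and the reduction to an ordinary differential system. In Section \ref{sec:limit} we study the equations of the layer and the wall, and discuss the scope of the theorem. Section \ref{sec:shoot} gives the asymptotics of the solutions that start from an axis. The main results are proved in Section \ref{sec:proofs}.

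\section{Preliminaries}\label{sec:prel}

\subsection{Orlicz functions and weak solutions}
As in \cite{KS}, an Orlicz function is an increasing function $\vp\in C^1([0,\infty))\cap C^2((0,\infty))$ with $\vp(0)=0$ such that $t\vp''(t)/\vp'(t)$ lies between two positive constants. Matrices carry the Frobenius norm. A map $u\in W^{1,\vp}_\loc(\Omega;\Rn)$ is a weak solution of \eqref{eq:OL} if
$$\int_\Omega V_\vp(Eu):E\eta\,dx=0\quad\text{for all }\eta\in C_0^\infty(\Omega;\Rn).$$

We use the Poincar\'e--Miranda theorem \cite{Ku}: a continuous map from a box $\prod_{i=1}^N[s_i,t_i]$ to $\R^N$ has a zero if, for each $i$, its $i$th component is positive on one of the faces $\{z_i=s_i\}$, $\{z_i=t_i\}$ and negative on the other.

\subsection{Equivariant fields and the reduced system}
Let $p>2$ and $n=d_1+d_2$ with $d_1,d_2\geq2$. For $x=(x_1,x_2)\in\R^{d_1}\times\R^{d_2}$ write $|x_1|=r\cos\theta$ and $|x_2|=r\sin\theta$, and set $e_r=\nabla r$ and $e_\theta=r\nabla\theta$. Given $\alpha\in(-1,0)$, put
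$$k=1+\alpha,\qquad\lambda=(p-1)\alpha,\qquad\gamma=\lambda k+(n-1)\alpha.$$
We look for solutions of the form
\begin{equation}\label{eq:ansatz}
u(x)=r^\alpha\big(a_1(\theta)x_1,\,a_2(\theta)x_2\big)=r^k(Pe_r+Te_\theta).
\end{equation}
Here and below
$$P=a_1\cos^2\theta+a_2\sin^2\theta,\qquad T=(a_2-a_1)\sin\theta\cos\theta,\qquad S=a_1\sin^2\theta+a_2\cos^2\theta,$$
$$H=(d_2-1)\cot\theta-(d_1-1)\tan\theta,\qquad h=\tfrac1n(d_2\cot\theta-d_1\tan\theta).$$
We have $P^2+2T^2+S^2=a_1^2+a_2^2$. Since $a_1=P-T\tan\theta=S-T\cot\theta$ and $a_2=P+T\cot\theta=S+T\tan\theta$, we also have
\begin{equation}\label{eq:sums}
\begin{aligned}
(d_1-1)a_1+(d_2-1)a_2&=(n-2)P+HT,\\
(d_2-1)a_2\cot\theta-(d_1-1)a_1\tan\theta&=HS+(n-2)T.
\end{aligned}
\end{equation}

The \emph{reduced system} for the unknowns $(a_1,a_2,J,K)$ is
\begin{equation}\label{eq:ODE}
\begin{aligned}
a_1'&=2J-\alpha T-K\tan\theta,\\
a_2'&=2J-\alpha T+K\cot\theta,\\
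J'&=-HJ-gY-\gamma P,\\
K'&=-nhK-gX-(n+2+\lambda)J-(p-2)\alpha T,
\end{aligned}
\end{equation}
where $Y=T+J$, $X=S+K$, and
\begin{align}
w^2&=(d_1-1)a_1^2+(d_2-1)a_2^2+k^2P^2+2Y^2+X^2,\label{eq:w}\\
g&=\frac{(n-2)\big((2P-S)J+(T-J)K\big)-H(2J^2+K^2)+Z}{w^2/(p-2)+2Y^2+X^2},\label{eq:g}\\
Z&=-\alpha T\big((n-2+k^2)P+HT\big)+Y\big(2(k^2-1-\gamma)P-\lambda X\big).\notag
\end{align}
We consider it only where $w>0$. For $\alpha=0$, the solutions with $J=K=0$ would be the linear maps.

\begin{lemma}\label{lem:reduction}
Along a solution of \eqref{eq:ODE} we have $g=(p-2)w'/w$. The field \eqref{eq:ansatz} satisfies $|Eu|=r^\alpha w$ and solves \eqref{eq:p} classically in the corresponding range of angles.
\end{lemma}

\begin{proof}
The first two equations give
\begin{equation}\label{eq:PT}
P'=2Y-\alpha T,\qquad T'=X-P,
\end{equation}
and $S'=2J-(2+\alpha)T+(\cot\theta-\tan\theta)K$. Adding the last two equations, we get
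\begin{equation}\label{eq:YX}
Y'=X-P-HJ-gY-\gamma P,\qquad X'=-2T-HK-nJ-gX-\lambda Y.
\end{equation}
By \eqref{eq:PT} and the formulas for the strain in polar coordinates, $r^{-\alpha}Eu$ has the matrix $\left(\begin{smallmatrix}kP&Y\\Y&X\end{smallmatrix}\right)$ in the frame $e_r,e_\theta$. On the orthogonal complement it has the eigenvalues $a_i$, with multiplicities $d_i-1$. Hence $|Eu|=r^\alpha w$. By \eqref{eq:sums},
$$ww'=(2J-\alpha T)\big((n-2)P+HT\big)+K\big(HS+(n-2)T\big)+k^2PP'+2YY'+XX'.$$
After inserting \eqref{eq:PT} and \eqref{eq:YX}, the right hand side becomes the numerator of \eqref{eq:g} minus $g(2Y^2+X^2)$. Thus $ww'=gw^2/(p-2)$.

It follows that the divergence of $|Eu|^{p-2}Eu$ equals $r^{\lambda-1}w^{p-2}$ times
\begin{align*}
&\big[(\lambda+n-1)kP+Y'+(g+H)Y-X-(d_1-1)a_1-(d_2-1)a_2\big]e_r\\
&\quad+\big[(\lambda+n)Y+X'+(g+H)X+(d_1-1)a_1\tan\theta-(d_2-1)a_2\cot\theta\big]e_\theta.
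\end{align*}
Both brackets vanish by \eqref{eq:sums} and \eqref{eq:YX}.
\end{proof}

Exchanging the two factors of $\Rn$ gives the symmetry
\begin{equation}\label{eq:mirror}
(d_1,d_2,\theta,a_1,a_2,J,K)\mapsto(d_2,d_1,\tfrac\pi2-\theta,a_2,a_1,-J,K)
\end{equation}
of \eqref{eq:ODE}. It preserves $P$ and $w$ and changes the sign of $T$.

\subsection{Solutions starting from the axis}\label{ssec:axis}
Consider a system
\begin{equation}\label{eq:Fuchs}
\theta z'+Az=\theta G(\theta,z),
\end{equation}
where $A$ is a nonnegative diagonal matrix and $G$ is smooth. For each $z^0\in\ker A$ it has a unique continuous solution on a short interval $[0,\epsilon]$ with $z(0)=z^0$. The solution depends continuously on $z^0$ and on parameters in $G$. This follows from the contraction principle, applied to
$$z(\theta)=z^0+\theta\int_0^1t^AG(t\theta,z(t\theta))\,dt.$$

In the variables $z=(a_1,a_2,J/\theta+\gamma a_1/d_2,K/\theta)$, each of $T,J,K,g$ is $\theta$ times a smooth function. Therefore \eqref{eq:ODE} takes the form \eqref{eq:Fuchs} with $A=\operatorname{diag}(0,0,d_2,d_2+1)$. For $a_1^0,a_2^0>0$ we obtain a solution with $a_i(0)=a_i^0$, which we call the \emph{axis solution}. It satisfies
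\begin{equation}\label{eq:axis}
J/\theta\to-\gamma a_1^0/d_2,\qquad K/\theta\to0,\qquad a_i'\to0\qquad\text{as }\theta\to0.
\end{equation}

\section{Two limit equations}\label{sec:limit}

\subsection{The layer equation}
For $b,\Gamma>0$ consider the planar system
\begin{equation}\label{eq:layer}
\dot J=-G(1+J),\qquad\dot K=-G(b+K)-J,\qquad G=\frac{bJ+(1-J)K}{\Gamma+2(1+J)^2+(b+K)^2}.
\end{equation}

\begin{lemma}\label{lem:layer}
A solution of \eqref{eq:layer} that starts in the half strip $\{0<J<1,\ K<0\}$ stays there for all later times, and $K\to-\infty$.
\end{lemma}

\begin{proof}
The vector field is bounded on the half strip. It points strictly inward on the boundary, except at the equilibrium $(0,0)$. This gives the first claim.

The function $L=(b+K)/(1+J)$ is smaller than $b$ in the half strip, and $\dot L=-J/(1+J)<0$. If $L$ were bounded below along the solution, the orbit would be bounded. Its limit set would be an invariant subset of $\{J=0\}$, and hence the origin. This is impossible, because $L=b$ there. Thus $L\to-\infty$, and so $K\to-\infty$.
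\end{proof}

\subsection{The wall equation}
For $\sigma\in\R$ consider the Riccati equation
\begin{equation}\label{eq:wall}
\frac{dj}{ds}=\frac{\cos^2s-j^2}{\sin s}-2\Big(s+\sigma-\frac\pi2\Big)\cos s,\qquad0<s<\pi.
\end{equation}

\begin{lemma}\label{lem:wall}
For every $\sigma$, equation \eqref{eq:wall} has exactly one maximal solution $j_\sigma$ that takes values in $[0,2]$ for all small $s>0$. There is $\sigma_*\in(0,\infty)$ such that for $\sigma<\sigma_*$ the function $j_\sigma$ exists on $[0,\frac\pi2]$ and depends continuously on $\sigma$. Moreover, $m(\sigma):=j_\sigma(\frac\pi2)$ satisfies
$$m(\sigma)>0\quad\text{for }\sigma\leq0,\qquad m(\sigma)\to-\infty\quad\text{as }\sigma\uparrow\sigma_*.$$
\end{lemma}

\begin{proof}
The substitution $j=1+s\big(z+\frac{\pi-2\sigma}3\big)$ turns \eqref{eq:wall} into \eqref{eq:Fuchs} with $A=3$. This gives a solution $j_\sigma$ with $j_\sigma(0)=1$, continuous in $\sigma$. Let $j$ be another solution with values in $[0,2]$ near $0$. Then
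$$(j-j_\sigma)'=-\frac{j+j_\sigma}{\sin s}(j-j_\sigma),$$
and $j+j_\sigma\geq\frac12$ near $0$. Hence $j-j_\sigma$ is either zero or unbounded as $s\to0$, which proves uniqueness.

On $[s_0,\frac\pi2]$ with $s_0>0$ we have $j_\sigma'\leq C$, locally uniformly in $\sigma$. So $j_\sigma$ can cease to exist only by tending to $-\infty$. If $\sigma\leq0$, then $j_\sigma'\geq-j_\sigma^2/\sin s$ on $(0,\frac\pi2]$, so $j_\sigma$ exists and is positive there. If $\sigma$ is large, then $j_\sigma'\leq-j_\sigma^2-100$ on $[\frac\pi6,\frac\pi3]$, and no function satisfies this on the whole interval.

The set of $\sigma$ for which $j_\sigma$ exists on $[0,\frac\pi2]$ is open. Let $\sigma_*\in(0,\infty)$ be the smallest number outside it. Suppose that $m(\sigma)$ stays bounded below along a sequence $\sigma\uparrow\sigma_*$. Since $j_\sigma'\leq C$, the functions $j_\sigma$ are then uniformly bounded on $[s_0,\frac\pi2]$. Hence $j_{\sigma_*}$ exists on $[0,\frac\pi2]$, a contradiction.
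\end{proof}

For $\sigma<\sigma_*$ we also define the continuous function
$$\Pi(\sigma):=2\sigma-\pi+2+2\int_0^{\pi/2}j_\sigma(s)\,ds.$$

\subsection{Discussion on optimality}
Theorem \ref{thm:main} has no analogue for the full gradient, by \cite{U}, and none in the plane. We do not claim that its range of $n$ and $p$ is optimal, and the proof does not give numerical values of $p_0$ and $C_0$. The case $n=3$ remains open. Our solutions are not divergence free, so the theorem does not cover the $p$-Stokes system. It also does not decide the scalar question, raised in \cite{KS}, of the optimal range of $\psi$ for which $V_\psi(\nabla u)\in W^{1,2}_\loc$.

\section{Main result for the axis solution}\label{sec:shoot}

Define $\theta_*$ by $\cos^2\theta_*=d_1/n$, so that $h(\theta_*)=0$. We describe the axis solution by three parameters $(P_*,T_*,\sigma)$. Its initial values are
$$a_1^0=P_*-T_*\tan\theta_*,\qquad a_2^0=P_*+T_*\cot\theta_*.$$
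Let $P_0,T_0,S_0$ be the functions $P,T,S$ formed with the constants $a_i^0$. Then $P_0(\theta_*)=P_*$ and $T_0(\theta_*)=T_*$. With $\rho=(P_*^2+T_*^2)^{1/2}$ we have
$$P_0+hT_0=P_*,\qquad d_1(a_1^0)^2+d_2(a_2^0)^2=n\rho^2.$$
Put
\begin{equation}\label{eq:D}
D=\Big((a_1^0)^2+(a_2^0)^2+\frac{n\rho^2}{p-2}\Big)^{1/2},\qquad\ell=\frac{T_*}{P_*+D},
\end{equation}
\begin{equation}\label{eq:I}
I=-\frac{d_1}{2n}\log(1-\ell\tan\theta_*)-\frac{d_2}{2n}\log(1+\ell\cot\theta_*).
\end{equation}
By concavity of the logarithm, $I>0$. Finally we choose
\begin{equation}\label{eq:alpha}
\alpha=-\exp\Big(-nI-\sqrt n\,\ell\big(\sigma-\tfrac\pi2\big)\Big).
\end{equation}

\begin{proposition}\label{prop:shoot}
For every $b_0\geq2$ there is $\mu_0>0$ with the following property. Let $0<\mu\leq\mu_0$, $2\leq b\leq b_0$ and $\bar\sigma<\sigma_*$. Consider a sequence of data with
$$n\to\infty,\qquad d_1/n\to\tfrac12,\qquad p/n\to\mu,\qquad(P_*,T_*,\sigma)\to(b,1,\bar\sigma).$$
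For large $n$, the axis solution exists beyond the first positive zero $\theta_c$ of $T$, and
\begin{gather*}
\sqrt n(\theta_c-\theta_*)\to\bar\sigma,\qquad J(\theta_c)\to m(\bar\sigma),\qquad K(\theta_c)/\sqrt n\to-1,\\
\sqrt n\big(P(\theta_c)-P_*\big)\to\Pi(\bar\sigma),\qquad w(\theta_c)-\sqrt n\,\rho\to0.
\end{gather*}
In particular $T'(\theta_c)=K(\theta_c)<0$.
\end{proposition}

The rest of this section proves the proposition. Constants may depend on $b,\mu,\bar\sigma$ but not on $n$. Since the asserted limits are specified, we may pass to subsequences. Note that $\theta_*\to\frac\pi4$ and $(a_1^0,a_2^0)\to(b-1,b+1)$, and that $|\alpha|\leq e^{-cn}$. We write
$$y=(J,K),\qquad\theta_e=\theta_*+\frac{\sigma-\pi/2}{\sqrt n}.$$

\subsection{Linearization}
By \eqref{eq:axis}, the inequality
\begin{equation}\label{eq:small}
|y(\theta)|\leq\theta/n
\end{equation}
holds near $\theta=0$. As long as it holds and $\theta\leq\frac\pi3$, the first two equations of \eqref{eq:ODE} give $a_i=a_i^0+O(1/n)$. The denominator in \eqref{eq:g} is then $\Delta+O(1/n)$, where $\Delta:=D^2-P_0^2\geq c$. Moreover,
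$$Z=n|\alpha|\big(T_0\Xi+o(1)\big),\qquad\Xi:=P_*+2(1+\mu)P_0+\mu S_0.$$
The quadratic terms in \eqref{eq:g} are $O(n|y|^2/\theta)=O(|y|)$. Therefore, uniformly in $\theta$,
\begin{equation}\label{eq:lin}
y'=n(By-hy)+n|\alpha|\big(F+o(1)\big)+O(|y|/\theta),
\end{equation}
with the bounded coefficients
$$B=-\frac1\Delta\begin{pmatrix}T_0\\S_0\end{pmatrix}\begin{pmatrix}2P_0-S_0&T_0\end{pmatrix}-\begin{pmatrix}0&0\\1&0\end{pmatrix},\qquad
F=\begin{pmatrix}(1+\mu)P_0\\\mu T_0\end{pmatrix}-\frac{T_0\Xi}\Delta\begin{pmatrix}T_0\\S_0\end{pmatrix}.$$
Direct multiplication shows that
$$Be_\pm=\frac{T_0}{P_0\pm D}\,e_\pm,\qquad e_\pm=(T_0,\ S_0-P_0\mp D).$$
If we write $F=F_+e_++F_-e_-$, then
$$2DF_+=(1+\mu)\frac{P_0(D+S_0-P_0)}{T_0}-\mu T_0-\frac{T_0\Xi}{D+P_0}.$$
For large $n$ we have $D\geq\mu^{-1/2}$, $P_0\geq\frac12$ and $0<T_0\leq2$. For $\mu\leq1$, the functions $P_0,S_0,\Xi$ are bounded in terms of $b_0$. We can therefore fix $\mu_0=\mu_0(b_0)$ so small that
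\begin{equation}\label{eq:Fplus}
F_+\geq c>0.
\end{equation}
The source in \eqref{eq:lin} is really $-n\alpha F$, so this is where the sign of $\alpha$ matters.

The eigenvalues of $B-h$ are
$$\Lambda_\pm=-h+\frac{T_0}{P_0\pm D}.$$
Set $\xi_1=(a_1^0+D)\cos^2\theta$ and $\xi_2=(a_2^0+D)\sin^2\theta$, so that $\xi_1+\xi_2=P_0+D$. Then
$$\Lambda_+=\Phi'=\frac1{\sin\theta\cos\theta}\Big(\frac{\xi_2}{\xi_1+\xi_2}-\frac{d_2}n\Big),\qquad
\Phi:=\frac12\log(\xi_1+\xi_2)-\frac{d_1}{2n}\log\xi_1-\frac{d_2}{2n}\log\xi_2.$$
Thus $\Lambda_+$ has exactly one zero $\theta_0$, given by $\xi_2/\xi_1=d_2/d_1$. On compact subintervals of $(0,\frac\pi2)$, the quotient $\Lambda_+/(\theta-\theta_0)$ lies between positive constants. Since $a_2^0-a_1^0\to2$, we have $c\leq\theta_0\leq\theta_*-c$. Evaluating at $\theta_0$ and $\theta_*$ gives
$$\Phi(\theta_*)-\Phi(\theta_0)=I,\qquad\Phi'(\theta_*)=\ell.$$
By Taylor's formula, the choice \eqref{eq:alpha} therefore means that
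\begin{equation}\label{eq:calibrate}
c\leq|\alpha|\,e^{n(\Phi(\theta_e)-\Phi(\theta_0))}\leq C.
\end{equation}

\subsection{Growth of the unstable mode}

\begin{lemma}\label{lem:growth}
There is $\theta_2=\theta_e+O(n^{-1}\log n)$ such that \eqref{eq:small} holds on $(0,\theta_2]$, with equality at $\theta_2$. At that point, $y/|y|-e_+/|e_+|\to0$.
\end{lemma}

\begin{proof}
Fix a small $\theta_1\in(0,\theta_0/2)$, independent of $n$. On $(0,\theta_1]$, equation \eqref{eq:lin} gives
$$|y|'\leq-\frac n{8\theta}|y|+Cn|\alpha|.$$
Hence $|y|\leq C|\alpha|\theta$ there, and \eqref{eq:small} persists up to $\theta_1$.

Fix a small $\epsilon>0$ such that $\Lambda_-\leq-c$ on $[\theta_1,\theta_*+\epsilon]$. Let $\theta_2\leq\theta_*+\epsilon$ be the largest angle up to which \eqref{eq:small} holds. On $[\theta_1,\theta_2]$ write $y=|\alpha|(\eta_+e_++\eta_-e_-)$. The frame $e_\pm$ is uniformly smooth and nondegenerate there, so
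$$\eta_\pm'=n\Lambda_\pm\eta_\pm+n\big(F_\pm+o(1)\big)+O(|\eta_+|+|\eta_-|),\qquad|\eta_\pm(\theta_1)|\leq C.$$
Introduce the nondecreasing weight
$$W(\theta)=\sqrt n\exp\big(n\Phi(\max\{\theta,\theta_0\})-n\Phi(\theta_0)\big),$$
and let $N=\max_{[\theta_1,\theta_2]}|\eta_+|/W$. The equation for $\eta_-$ gives $|\eta_-|\leq C+CNW/n$.

In the equation for $\eta_+$ we treat the term $O(|\eta_+|)$ as a bounded change of the coefficient $n\Lambda_+$. Variation of constants gives
\begin{equation}\label{eq:Duhamel}
\eta_+(\theta)=\mathcal K(\theta,\theta_1)\eta_+(\theta_1)+\int_{\theta_1}^\theta\mathcal K(\theta,t)\Big(nF_+(t)+o(n)+O\big(NW(t)/n\big)\Big)dt,
\end{equation}
where $\mathcal K(\theta,t)=\exp(n\Phi(\theta)-n\Phi(t)+O(1))$. Since $\Phi$ decreases up to its nondegenerate minimum at $\theta_0$ and then increases,
$$\mathcal K(\theta,t)W(t)\leq CW(\theta)\quad(t\leq\theta),\qquad n\int_{\theta_1}^\theta\mathcal K(\theta,t)\,dt\leq CW(\theta).$$
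For $\theta\geq\theta_0$, the left hand side of the second inequality is also at least $cW(\theta)$.

Thus \eqref{eq:Duhamel} gives $N\leq C+CN/n$, and so $N\leq C$. All terms of \eqref{eq:Duhamel} other than the one containing $F_+$ are therefore $o(W)$. With \eqref{eq:Fplus} we obtain $|y|\leq C|\alpha|W$ on $[\theta_1,\theta_2]$, and
$$\eta_+\geq cW,\qquad\eta_-=o(\eta_+)\qquad\text{for }\theta_0\leq\theta\leq\theta_2.$$
For $\theta\leq\theta_0$ the quantity $|\alpha|W$ is exponentially small. For $\theta\geq\theta_0$ it is comparable to $\sqrt n\,e^{n(\Phi(\theta)-\Phi(\theta_e))}$, by \eqref{eq:calibrate}. The lower bound for $\eta_+$ shows that $\theta_2<\theta_e$, so equality holds in \eqref{eq:small} at $\theta_2$. Since $\Phi'\geq c$ near $\theta_e$, the upper bound for $|y|$ then shows that $\theta_2\geq\theta_e-Cn^{-1}\log n$.
\end{proof}

\subsection{Passage through the layer}

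\begin{lemma}\label{lem:cross}
Let $R>1$. Along a subsequence there is $\theta_3=\theta_e+O(n^{-1}\log n)$ such that
$$K(\theta_3)=-R,\qquad0<J(\theta_3)<1,\qquad a_i=a_i^0+O(n^{-1}\log n)\quad\text{on }[0,\theta_3].$$
\end{lemma}

\begin{proof}
Use the variable $\tau=n(\theta-\theta_2)$. As long as $y$ is bounded and $\tau=O(\log n)$, we have $a_i=a_i^0+O(n^{-1}\log n)$. In this range $(P,T,S)\to(b,1,b)$, while $h\to0$ and $H/n\to0$. Hence
\begin{equation}\label{eq:tolayer}
\frac{dy}{d\tau}=\mathcal L(y)+o(1)|y|+O(|\alpha|),
\end{equation}
where $\mathcal L$ is the vector field \eqref{eq:layer} with $\Gamma=(b^2+1)/\mu$.

The derivative of $\mathcal L$ at the origin is the limit of $B(\theta_*)$. It has one positive and one negative eigenvalue. The eigenvector of the positive one is $\lim e_+(\theta_*)=(1,-\lim D)$. Let $y_\pm$ be the coordinates of $y$ in the limiting eigenbasis. Choose $\kappa>0$ so that the cone $\{y_+>0,\ |y_-|\leq\kappa y_+\}$ lies in $\{J>0>K\}$.

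By Lemma \ref{lem:growth}, at $\tau=0$ the solution is inside this cone and $y_+\geq c/n$, which is much larger than $|\alpha|$. Let $\delta\in(0,1)$ be small. While $|y|\leq\delta$, equation \eqref{eq:tolayer} shows that $dy_+/d\tau\geq cy_+$ in the cone and that $|y_-|/y_+$ decreases on its boundary. So the solution stays in the cone and reaches $|y|=\delta$ at a time $\tau=O(\log n)$.

Along a subsequence, these exit points converge to a point of the half strip of Lemma \ref{lem:layer}. The solution of \eqref{eq:layer} from that point stays in the half strip and reaches $K=-R-1$ in finite time. The claim follows from \eqref{eq:tolayer} by continuous dependence on this finite interval.
\end{proof}

\subsection{Convergence in the wall: Let $n\to\infty$}

\begin{proof}[Proof of Proposition \ref{prop:shoot}]
Consider a region in which
\begin{equation}\label{eq:region}
|P|,\ |T|,\ |J|,\ \sqrt n|\theta-\theta_*|\leq M,\qquad-2\sqrt n\leq K\leq-R,
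\end{equation}
with $R$ large in terms of $M$. The error terms in the next three displays depend on $M$ but not on $R$. In this region $|H|\leq C\sqrt n\leq Cn/|K|$. The numerator in \eqref{eq:g} is $n(T-J)K-HK^2+O(n)$, and the denominator is $K^2+O(|K|)$. Thus
\begin{equation}\label{eq:gwall}
g=\frac{n(T-J)}K-H+O\Big(\frac n{K^2}\Big).
\end{equation}
Inserting this into \eqref{eq:ODE} gives
$$K'=-nT+O\Big(\frac n{|K|}\Big),\qquad J'=HT+\frac{n(T^2-J^2)}{|K|}+O\Big(\frac n{K^2}\Big).$$
By \eqref{eq:PT}, $T'=K+O(1)$ and $P'=O(1)$. Let $\theta_3$ be given by Lemma \ref{lem:cross}, and put $s=\sqrt n(\theta-\theta_3)$ and $U=-K/\sqrt n$. Then
\begin{equation}\label{eq:rescaled}
\frac{dT}{ds}=-U+o(1),\qquad\frac{dU}{ds}=T+O\Big(\frac1{|K|}\Big),\qquad
\frac{dJ}{ds}=\frac H{\sqrt n}T+\frac{T^2-J^2+O(1/|K|)}U.
\end{equation}
Since $h'(\theta_*)\to-2$, we have $H/\sqrt n\to-2(s+\bar\sigma-\frac\pi2)$, locally uniformly in $s$.

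At $s=0$ we have $T\to1$, $U=R/\sqrt n$ and $0<J<1$. Take $M=b+|\bar\sigma|+4$. We claim that if $R$ is fixed large and $s_0>0$ is fixed small, then for large $n$
\begin{equation}\label{eq:trap}
|T-1|\leq\tfrac14,\qquad0\leq J\leq2,\qquad\frac R{\sqrt n}+\frac s2\leq U\leq2s_0\qquad\text{for }0\leq s\leq s_0.
\end{equation}
Indeed, while these bounds hold, so does \eqref{eq:region}, and $\frac12<dU/ds<\frac32$. This preserves the bounds on $U$ and gives $|T-1|\leq2s_0^2+o(1)$. Moreover,
$$U\frac{dJ}{ds}=T^2-J^2+O(R^{-1}+s_0),$$
which is positive at $J=0$ and negative at $J=2$. This proves \eqref{eq:trap}.

By \eqref{eq:trap}, $1/|K|$ is bounded and tends to zero for each $s\in(0,s_0]$. The first two equations of \eqref{eq:rescaled} then give $(T,U)\to(\cos s,\sin s)$ uniformly on $[0,s_0]$. By the third, a subsequence of $J$ converges locally uniformly on $(0,s_0]$ to a solution of \eqref{eq:wall} with values in $[0,2]$. By Lemma \ref{lem:wall}, this solution is $j_{\bar\sigma}$.

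Since $\bar\sigma<\sigma_*$, the function $j_{\bar\sigma}$ exists on $[0,s_1]$ for some $s_1\in(\frac\pi2,\pi)$. On $[s_0,s_1]$, the system \eqref{eq:rescaled}, with a larger $M$, is a regular perturbation of its limit. Hence the solution exists up to $s_1$, and $(T,U,J)\to(\cos s,\sin s,j_{\bar\sigma})$ uniformly on $[s_0,s_1]$.

On $(0,\theta_3]$ we have $a_2>a_1$, and so $T>0$. The first positive zero of $T$ therefore occurs at $s=\frac\pi2+o(1)$. This gives the first three limits. By Lemma \ref{lem:cross} and $P_0'=2T_0$, we have $\sqrt n(P(\theta_3)-P_*)\to2\bar\sigma-\pi$. Integrating $P'=2(T+J)-\alpha T$ from $\theta_3$ to $\theta_c$ gives the fourth limit.

Finally, Lemma \ref{lem:cross} gives $w(\theta_3)^2=n\rho^2+O(\log n)$. By Lemma \ref{lem:reduction}, \eqref{eq:gwall} and \eqref{eq:trap},
$$\Big|\log\frac{w(\theta_c)}{w(\theta_3)}\Big|\leq\frac1{p-2}\int_{\theta_3}^{\theta_c}|g|\,d\theta\leq\frac Cn\int_0^{s_1}\frac{ds}U\leq\frac{C\log n}n.$$
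Thus $w(\theta_c)=\sqrt n\,\rho+o(1)$.
\end{proof}

\section{Proofs of main results}\label{sec:proofs}

\subsection{Matching of two axis solutions}

\begin{lemma}\label{lem:match}
There is $\mu>0$ such that the following holds for all large $p$ and $n=\lfloor p/\mu\rfloor$. For some splitting $n=d_1+d_2$ and some $\alpha\in(-1/p,0)$, the system \eqref{eq:ODE} has a solution on $(0,\frac\pi2)$ such that both it and its image under \eqref{eq:mirror} are axis solutions.
\end{lemma}

\begin{proof}
\emph{Choice of constants.} By Lemma \ref{lem:wall}, the function $m(\sigma)+m(-\sigma)$ is positive at $0$ and tends to $-\infty$ as $\sigma\uparrow\sigma_*$. Hence we can fix $0<\epsilon_0<\sigma_1<\sigma_2<\sigma_*$ such that
\begin{equation}\label{eq:signs}
m(\sigma_1)+m(t-\sigma_1)>0>m(\sigma_2)+m(t-\sigma_2)\qquad\text{for }|t|\leq\epsilon_0.
\end{equation}
Put
$$L=1+2\max_{[-\sigma_2-\epsilon_0,\,\sigma_2]}|\Pi|,\qquad A=5(3\sigma_2+1),$$
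and fix $b_0>2$ with $A/(b_0^2+1)\leq\sigma_1/2$. Let $\mathcal Q$ be the box
$$(t_0,\sigma,t_1,t_2,b)\in[-\epsilon_0,\epsilon_0]\times[\sigma_1,\sigma_2]\times[-L,L]\times[-1,1]\times[2,b_0].$$
None of these choices depends on $\mu$. The number $\mu\leq\mu_0(b_0)$ will be fixed below. Let
$$n=\lfloor p/\mu\rfloor,\qquad d_1=\Big\lfloor\frac n2+\frac{3A}{4\mu}\sqrt n\Big\rfloor,\qquad d_2=n-d_1.$$
Then $\zeta:=\cot\theta_*-\tan\theta_*=(d_1-d_2)/\sqrt{d_1d_2}$ satisfies $\sqrt n\,\zeta\to3A/\mu$ as $p\to\infty$.

\emph{The matching conditions.} To each point of $\mathcal Q$ we attach two axis solutions as in Section \ref{sec:shoot}. The first has dimensions $(d_1,d_2)$ and parameters $(P_*,T_*,\sigma)=(b,1,\sigma)$, so that $\rho^2=b^2+1$. The second, marked by tildes, has dimensions $(d_2,d_1)$ and parameters determined by
$$\tilde P_*=b+\frac{t_1}{\sqrt n},\qquad\tilde\rho=\rho+\frac{t_2}{\sqrt n},\qquad\tilde\sigma=t_0-\sigma.$$
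Thus $\tilde T_*=1+O(n^{-1/2})$, $\tilde\theta_*=\frac\pi2-\theta_*$ and $\tilde\zeta=-\zeta$. Each solution has its own exponent, given by \eqref{eq:alpha}. Proposition \ref{prop:shoot} applies to every convergent sequence of points of $\mathcal Q$. By compactness, the following functions are defined on $\mathcal Q$ for large $p$ and converge uniformly as $p\to\infty$:
\begin{align*}
f_1&:=\sqrt n\big(\theta_c+\tilde\theta_c-\tfrac\pi2\big)\to t_0,\\
f_2&:=J(\theta_c)+\tilde J(\tilde\theta_c)\to m(\sigma)+m(t_0-\sigma),\\
f_3&:=\sqrt n\big(\tilde P(\tilde\theta_c)-P(\theta_c)\big)\to t_1+\Pi(t_0-\sigma)-\Pi(\sigma),\\
f_4&:=\tilde w(\tilde\theta_c)-w(\theta_c)\to t_2.
\end{align*}
They are continuous on $\mathcal Q$, because the zeros $\theta_c$ and $\tilde\theta_c$ are simple. The fifth function is explicit:
$$f_5:=\frac1{\sqrt n}\log\frac{\tilde\alpha}\alpha=\sqrt n(I-\tilde I)+\ell\big(\sigma-\tfrac\pi2\big)-\tilde\ell\big(\tilde\sigma-\tfrac\pi2\big).$$

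\emph{The sign of $f_5$.} Let $\beta=\sqrt{(p-2)/n}$. By \eqref{eq:D} and \eqref{eq:I},
$$\ell=\frac{\beta T_*}{\beta P_*+\sqrt{\rho^2+\beta^2((a_1^0)^2+(a_2^0)^2)}},\qquad I=\frac{\ell^2}4-\frac{\zeta\ell^3}6+\ell^4I_1(\ell,\zeta),$$
where $I_1$ is smooth near $(0,0)$. Regard $\ell$ and $I$ as smooth functions of $(P_*,T_*,\zeta,\beta)$. For small $\beta$ we have $\ell=\beta T_*/\rho+O(\beta^2)$ and $\partial_\zeta\ell=O(\beta^3)$. Therefore
$$\partial_\zeta I=-\frac{\beta^3T_*^3}{6\rho^3}+O(\beta^4),\qquad|\partial_{P_*}I|+|\partial_{T_*}I|=O(\beta^2).$$
We have $\beta^2\to\mu$ and $\sqrt n(\zeta-\tilde\zeta)\to6A/\mu$. The mean value theorem gives
$$f_5=\frac{\sqrt\mu}\rho\Big(2\sigma-t_0-\frac A{b^2+1}\Big)+O(\mu)+o(1)\qquad\text{as }p\to\infty,$$
uniformly on $\mathcal Q$, where the constant in $O(\mu)$ depends only on $\mathcal Q$ and $A$. The bracket is at most $-1$ when $b=2$, and at least $\sigma_1/2$ when $b=b_0$. We now fix $\mu$ so small that, for large $p$, $f_5<0$ on the face $b=2$ and $f_5>0$ on the face $b=b_0$.

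\emph{Conclusion.} By \eqref{eq:signs} and the choice of $L$, for large $p$ the functions $f_1,\dots,f_5$ have opposite signs on the opposite faces belonging to $t_0,\sigma,t_1,t_2,b$, respectively. By the Poincar\'e--Miranda theorem they have a common zero.

At this zero $\alpha=\tilde\alpha$. So the first solution and the image of the second under \eqref{eq:mirror} solve the same system. At $\theta_c=\frac\pi2-\tilde\theta_c$ both have $T=0$, that is, $a_1=a_2=P$. They also have the same values of $P$, $J$ and $w$. At this point \eqref{eq:w} reads
$$w^2=(n-2+k^2)P^2+2J^2+(P+K)^2,$$
and $P+K<0$ for both solutions by Proposition \ref{prop:shoot}. Hence their values of $K$ agree too, and they join to one solution on $(0,\frac\pi2)$. Finally $-1/p<\alpha<0$, because $|\alpha|\leq e^{-cn}$.
\end{proof}

\subsection{The singular solution}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $C_0=1/\mu$ and $n=n_p=\lfloor p/\mu\rfloor$. Define $u$ by \eqref{eq:ansatz} with the solution from Lemma \ref{lem:match}. It is homogeneous of degree $k=1+\alpha\in(0,1)$.

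By \eqref{eq:axis}, applied at both ends, $a_i\in C^1([0,\frac\pi2])$ and $a_i'(0)=a_i'(\frac\pi2)=0$. Hence $u\in C^1(\Rn\setminus\{0\})$ and $|Du|\leq Cr^\alpha$. Since $p\alpha>-1$, we have $u\in W^{1,p}_\loc(\Rn)$. The function $w$ is continuous and positive on $[0,\frac\pi2]$, which gives \eqref{eq:blowup}.

By Lemma \ref{lem:reduction}, the stress $|Eu|^{p-2}Eu$ is divergence free outside $\{x_1=0\}\cup\{x_2=0\}$. Away from the origin it is locally bounded, and these two subspaces have codimension at least two. Cutting test functions off at distance $\epsilon$ from them causes an error $O(\epsilon)$. So \eqref{eq:p} holds weakly in $\Rn\setminus\{0\}$. Cutting off at distance $\epsilon$ from the origin causes an error $O(\epsilon^{n-1+\lambda})$, which tends to zero because $\lambda>-1$. Thus $u$ is a weak solution in $\Rn$.

In any larger dimension, the field $(x,x')\mapsto(u(x),0)$ is again a weak solution. Its symmetric gradient has norm $|Eu(x)|$, so it is not locally Lipschitz.
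\end{proof}

\subsection{Orlicz growth and higher integrability}
In the following proofs, $u$ is the solution in $\Rn$ just constructed, and $n\geq C_0p$.

\begin{proof}[Proof of Corollary \ref{cor:Orlicz}]
By \eqref{eq:blowup}, $|Eu|$ exceeds any given constant almost everywhere in a small ball around the origin. Under the assumption of (1), the systems \eqref{eq:OL} and \eqref{eq:p} therefore agree on $u$ in such a ball.

For (2), let $v_M$ minimize $\int_{B_1}\vp(|Ev|)\,dx$ in $Mu+W^{1,p}_0(B_1;\Rn)$. The minimizer exists by Korn's inequality and is a weak solution of \eqref{eq:OL}. Let $c=\lim_{t\to\infty}\vp(t)/t^p$. For every $\epsilon>0$ we have $|\vp(t)-ct^p|\leq\epsilon t^p+C_\epsilon$. Hence, as $M\to\infty$, the maps $v_M/M$ form a minimizing sequence for $\int_{B_1}|Ev|^p\,dx$ in $u+W^{1,p}_0(B_1;\Rn)$. By Korn's inequality and strict convexity, they converge weakly to the unique minimizer $u$. If \eqref{eq:noest} held, then dividing it by $M$ and passing to the limit would give $Eu\in L^\infty(B_{1/2})$, a contradiction.
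\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:HI}]
By \eqref{eq:blowup}, $Eu\notin L^s_\loc$ for $s\geq n_p/(1-k)$. Every Orlicz function satisfies $\psi'(t)\geq ct^\nu$ for $t\geq1$, with some $c,\nu>0$. Hence $V_\psi(Eu)\notin L^s_\loc$ for large finite $s$. By the Sobolev embedding, $V_\psi(Eu)\notin W^{1,n}_\loc$.
\end{proof}

\end{document}
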